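\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\Delta}
\def\G{\Gamma}
\def\a{\alpha}
\def\b{\beta}
\def\l{\lambda}
\DeclareMathOperator{\inte}{int}

\newtheorem*{theorem1*}{Linear Forms Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\title{On a theorem of Chalk, Rogers and Yeh}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chalk and Rogers, and independently Yeh, proved that a cylinder over a symmetric plane convex domain has the same critical determinant as its base. Cassels raised the question of whether the critical determinant of a Cartesian product of symmetric convex bodies is the product of those of its factors. We show that it is whenever both factors are two-dimensional, and we find all critical lattices when they are strictly convex. This gives the densest lattice packings of the bidisc and, for every pair of norms, the best constant in Dirichlet's theorem for two linear forms in two variables. The proof counts the boundary points of a critical lattice modulo 2.
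\end{abstract}

\maketitle

\section{Introduction}

In 1896 Minkowski \cite{Mink1} placed Dirichlet's approximation theorems within the geometry of numbers. They all follow from one statement about the cube.

\begin{theorem1*}
Every lattice in $\R^n$ of determinant less than $1$ contains a non-zero point with $|x_i|<1$ for $i=1,\dots,n$.
\end{theorem1*}

By a {\it body} we will mean a compact convex set $K\subset\R^n$ that has interior points and is symmetric about $0$. A body in $\R^2$ is a {\it domain}. A lattice is {\it admissible} for $K$ if $0$ is its only point in $\inte K$. The {\it critical determinant} $\D(K)$ is the least determinant of an admissible lattice, and the admissible lattices attaining it are {\it critical}. With $I=[-1,1]$, the linear forms theorem says that $\D(I^n)=\D(I)^n$. For any two bodies, the product of two critical lattices shows that
\begin{equation}\label{triv}
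\D(K_1\times K_2)\leq \D(K_1)\D(K_2).
\end{equation}

Mahler \cite{Mah} proved that equality holds in (\ref{triv}) for the circular cylinder. Two years later this was extended to every convex cylinder in $\R^3$.

\begin{theorem*}(Chalk--Rogers \cite{CR}, Yeh \cite{Yeh})
For every domain $K$ we have $\D(K\times I)=\D(K)$.
\end{theorem*}

Woods \cite{Woo} obtained the same formula when $K$ is a three-dimensional ball, while Davenport and Rogers \cite{DR} showed that it can fail badly for non-convex bases. The question of equality in (\ref{triv}) for convex bodies was raised by Cassels \cite[Ch.~IX]{Cas} and, in the language of packings, by Zong \cite{Zon}. Gargava \cite{Gar} has recently given a counterexample in higher dimensions.

For two domains there is a lower bound that comes from slicing. A section of a packing by translates of $K_1\times K_2$, taken parallel to the first factor, is a packing by translates of $K_1$. By a theorem of Rogers \cite{Rog} it is no denser than the best lattice packing of $K_1$. Hence
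\begin{equation}\label{slice}
\D(K_1\times K_2)\geq \tfrac14\,\D(K_1)\,\mathrm{area}\,K_2 .
\end{equation}
This gives equality in (\ref{triv}) if one of the domains tiles the plane, that is, if it is a parallelogram or a hexagon. We are not aware of any other pair of domains for which the question has been decided. For two unit discs (\ref{triv}) and (\ref{slice}) only place the critical determinant between $0.680\ldots$ and $0.75$.

\section{Products of two domains}

Our main result answers Cassels' question for all pairs of domains.

\begin{theorem}\label{t1}
For any two domains $K_1$ and $K_2$ we have
\[
\D(K_1\times K_2)=\D(K_1)\D(K_2).
\]
\end{theorem}

The theorem of Chalk, Rogers and Yeh follows on taking $K_2=I^2$, since $\D(K\times I^2)\leq\D(K\times I)\leq \D(K)$.

For a compact convex set $A$ with interior points, symmetric or not, the density of the densest lattice packing is $\delta_L(A)=\mathrm{vol}(A)/\D(A-A)$. Taking difference sets commutes with taking products, so Theorem \ref{t1} has the following consequence.

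\begin{corollary*}
For compact convex sets $A,B\subset\R^2$ with interior points we have $\delta_L(A\times B)=\delta_L(A)\delta_L(B)$. In particular, the bidisc $\{(z,w)\in\C^2;\,|z|\leq 1,|w|\leq1\}$ has critical determinant $\frac34$ and lattice packing density $\frac{\pi^2}{12}$.
\end{corollary*}

We can also describe the critical lattices. Write a point $v\in\R^2\times\R^2$ as $v=(x(v),y(v))$.

\begin{definition}
A lattice $L\subset \R^4$ is {\it split} for $K_1\times K_2$ if, after exchanging the two factors if necessary, $L\cap(\R^2\times\{0\})=\G\times\{0\}$ for a lattice $\G$ admissible for $K_1$, and the lattice $\Lambda=y(L)$ is admissible for $K_2$.
\end{definition}

A split lattice is admissible, and its determinant is $\det\G\det\Lambda\geq\D(K_1)\D(K_2)$.

\begin{theorem}\label{t2}
Let $K_1$ and $K_2$ be strictly convex domains. A lattice is critical for $K_1\times K_2$ if and only if it is split with $\G$ and $\Lambda$ both critical.
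\end{theorem}

Theorem \ref{t1} determines the sharp form of Dirichlet's theorem for $2\times2$ matrices.

\begin{theorem}\label{t3}
Let $F$ and $G$ be norms on $\R^2$ with closed unit balls $K_1$ and $K_2$, and put $\kappa=(\D(K_1)\D(K_2))^{-1/2}$. For every real $2\times 2$ matrix $\Theta$ and all sufficiently large $t$ there are $p,q\in\Z^2$ with
\begin{equation}\label{dir}
0<F(q)\leq t\quad\text{and}\quad G(p-\Theta q)\leq \kappa\, t^{-1}.
\end{equation}
For almost every $\Theta$ this is false if $\kappa$ is replaced by any smaller number.
\end{theorem}

For two Euclidean norms $\kappa=2/\sqrt3=1.1547\dots$, whereas Minkowski's convex body theorem gives $4/\pi=1.2732\dots$.

\subsubsection*{Remarks:}
The proof starts from two classical ideas. One is Swinnerton-Dyer's deformation argument \cite{SD}, which forces a critical lattice to have many boundary points. Applied to one factor at a time, it produces $7+7$ pairs of such points in the main case. The other is Minkowski's observation \cite{Mink1} that boundary points tend to lie in different classes of $L/2L$, of which there are $15$ non-zero ones. These two counts are compatible. The new step is Lemma \ref{key}, which uses the geometry of both planes to show that two classes must be empty.

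\bigskip
In \S\ref{GN} we collect some conditions under which a lattice splits. The deformation argument is in \S\ref{deform} and the count of classes is in \S\ref{quad}. We then prove the theorems in the order
\[
\ref{t2}\rightarrow\ref{t1}\rightarrow\ref{t3}
\]
and end with a few remarks. Five elementary lemmas about plane norms are proved in the appendix.

\section{Geometry of numbers}\label{GN}

We need two standard facts. Every body has a critical lattice, and a critical lattice of a domain has at least three pairs $\pm u$ of points on its boundary (see \cite[Ch.~V]{Cas}). Until the proof of Theorem \ref{t2} is complete, all domains are assumed to be strictly convex.

\begin{lemma}\label{hex}
Let $\G$ be admissible for the domain $K$ and have three pairs of points on $\partial K$.
\begin{enumerate}[label=(\roman*)]
\item These points are $\pm u,\pm w,\pm(u-w)$ for a basis $u,w$ of $\G$.
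\item Every coset of $\G$ in $\R^2$, other than $\G$ itself, contains points $z_1,z_2,z_3\in\inte K$ whose differences generate $\G$ and for which $z_1+z_2\in\inte K$.
\end{enumerate}
In particular $\G+\inte K=\R^2$.
\end{lemma}

\begin{proof}
By strict convexity, the triangle formed by $0$ and two independent points of $\G\cap\partial K$ contains no further point of $\G$. So any two such points form a basis, and (i) follows.

The points of a coset are the vertices of a tiling by triangles with sides $\pm u,\pm w,\pm(u-w)$. Let $z_1,z_2,z_3$ be the vertices of a triangle containing $0$. Write $0=\sum\l_iz_i$ with $\sum\l_i=1$ and $\l_1\geq\l_2\geq\l_3\geq0$. Since $0$ is not a vertex, $\l_2>0$. Now $z_i=\sum_j\l_j(z_i-z_j)$ lies in $\inte K$, where for $i=3$ we use strict convexity. Finally,
\[
z_1+z_2=(\l_1-\l_2)(z_2-z_1)+\l_3(z_1-z_3)+\l_3(z_2-z_3),
\]
and these coefficients add up to at most $\l_1+\l_3<1$.
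\end{proof}

Let $F$ and $G$ be the norms with unit balls $K_1$ and $K_2$. For $v\in\R^4$ we abbreviate $F(x(v))$ to $F(v)$ and $G(y(v))$ to $G(v)$. In the rest of this section $L$ is admissible for $K_1\times K_2$. Thus
\begin{equation}\label{adm}
v\in L,\quad F(v)<1,\quad G(v)<1\quad\Longrightarrow\quad v=0.
\end{equation}
Each statement below has a counterpart with the two factors exchanged.

\begin{lemma}\label{cover}
If $L\supset\{0\}\times V$ for a lattice $V$ with $V+\inte K_2=\R^2$, then $L$ is split.
\end{lemma}

\begin{proof}
The intersection of $L$ with $\{0\}\times\R^2$ is a lattice admissible for $K_2$, and so $x(L)$ is a lattice. If $v\in L$ has $F(v)<1$, we may add a point of $\{0\}\times V$ to make $G(v)<1$. Then (\ref{adm}) gives $x(v)=0$. Hence $x(L)$ is admissible for $K_1$.
\end{proof}

The {\it contacts} of $L$ are the points of the finite sets
\[
C_1=\{c\in L;\ F(c)=1,\ G(c)<1\},\qquad C_2=\{c\in L;\ F(c)<1,\ G(c)=1\}.
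\]

\begin{lemma}\label{par}
Different pairs $\pm c$ of contacts lie in different non-zero classes of $L/2L$.
\end{lemma}

\begin{proof}
By (\ref{adm}) no contact lies in $2L$. Suppose that two contacts $c\neq\pm c'$ are congruent, with $c\in C_1$, say. Both $\frac12(c+c')$ and $\frac12(c-c')$ are non-zero points of $L$ with $G<1$. By strict convexity at least one of them has $F<1$, contrary to (\ref{adm}).
\end{proof}

Call two different pairs $\pm c,\pm c'$ in $C_1$ {\it twins} if $x(c)=x(c')$ for a suitable choice of signs. Their {\it gap} $v=c-c'$ is defined up to sign. It satisfies $x(v)=0$ and $1\leq G(v)<2$, so it is primitive in $L$ by (\ref{adm}).

\begin{lemma}\label{twin}
Suppose that $L$ is not split.
\begin{enumerate}[label=(\roman*)]
\item No three points of $C_1$ have the same image under $x$.
\item Two gaps that are congruent modulo $2L$ are equal up to sign.
\end{enumerate}
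\end{lemma}

\begin{proof}
(i) Suppose there are three such points, with images $p_1,p_2,p_3\in\inte K_2$ under $y$. If they were collinear, $C_1$ would contain three consecutive lattice points of that line, and the outer two would contradict Lemma \ref{par}. So the $p_i-p_j$ generate a lattice $V$, with $\{0\}\times V\subset L$.

The plane is tiled by the $V$-translates of two triangles. One has vertices $p_1,p_2,p_3$ and lies in $\inte K_2$. The other has vertices $p_i+p_j-p_1$ for $i<j$. It is covered by the three triangles that join its sides to the point $-p_1$, and these are
\[
(p_i-p_1)+\mathrm{conv}(-p_i,p_j,p_k)\subset V+\inte K_2,\qquad \{i,j,k\}=\{1,2,3\}.
\]
Thus $L$ is split by Lemma \ref{cover}, a contradiction.

(ii) If the gaps $v\neq\pm v'$ are congruent then, being primitive, they are independent. The points $\frac12(v\pm v')$ generate a subgroup $\{0\}\times V$ of $L$. The parallelogram with vertices $\pm\frac12y(v),\pm\frac12y(v')$ is a fundamental domain for $V$ and lies in $\inte K_2$. Again Lemma \ref{cover} gives a contradiction.
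\end{proof}

\section{Deforming a critical lattice}\label{deform}

For each $z\in\partial K_1$ fix a linear form $n_z$ with $n_z(z)=1$ and $n_z\leq 1$ on $K_1$, in such a way that $n_{-z}=-n_z$. A contact $c\in C_1$ defines a linear form
\[
f_c(D)=n_{x(c)}(Dc)
\]
on the eight-dimensional space of linear maps $D:\R^4\rightarrow\R^2$. Note that $f_{-c}=f_c$. Let $r_i$ be the dimension of the real span of $C_i$.

\begin{definition}
Say that a critical lattice is {\it rigid} if the span of $C_1$ contains $\R^2\times\{0\}$, the forms $f_c$ for $c\in C_1$ span a space of dimension at least $2r_1-1$, and the corresponding statements hold for $C_2$.
\end{definition}

\begin{lemma}\label{rigid}
Every critical lattice of $K_1\times K_2$ is a limit of rigid critical lattices.
\end{lemma}

\begin{proof}
Take an open neighborhood of the given lattice. Among the critical lattices in it, let $L$ have the fewest points in the closed set $K_1\times K_2$. We show that $L$ is rigid. By symmetry it suffices to consider $C_1$.

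Let $W$ be the common kernel of the $f_c$. For $D\in W$ put
\[
L_D=\{(x(v)+Dv,\,y(v));\ v\in L\}.
\]
If $D$ is small, only points of $L\cap(K_1\times K_2)$ can have their images in $K_1\times K_2$. Those with $G(v)=1$ keep this property. The other non-zero ones are the $c\in C_1$, and $x(c)+Dc$ stays on a supporting line of $K_1$. So $L_D$ is admissible. Its determinant is $\det(1+A)\det L$, where $A$ is the $2\times2$ matrix of the restriction of $D$ to $\R^2\times\{0\}$.

Since $L$ is critical, $\det(1+tA)\geq1$ for small $t$ of either sign. Therefore
\begin{equation}\label{tr}
\mathrm{tr}\,A=0\quad\text{and}\quad\det A\geq0\qquad\text{for all }D\in W.
\end{equation}
Suppose that some $e\in\R^2\times\{0\}$ is outside the span of $C_1$. Choose a linear form $\varphi$ that vanishes on $C_1$ and has $\varphi(e)=1$. Then $Dv=\varphi(v)x(e)$ defines an element of $W$ with $\mathrm{tr}\,A=1$, contrary to (\ref{tr}).

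Non-zero symmetric matrices of trace zero have negative determinant. So (\ref{tr}) shows that the image of $W$ under $D\mapsto A$ has dimension at most one. If $D\in W$ is small and $A=0$, then $L_D$ is critical. In that case $Dc=0$ for every $c\in C_1$, since otherwise $x(c)+Dc\notin K_1$ by strict convexity and $L_D$ would have fewer points in $K_1\times K_2$. The kernel of $D\mapsto A$ on $W$ thus has dimension at most $2(4-r_1)$. Hence $8-\dim W\geq 2r_1-1$.
\end{proof}

\section{Four contacts with even sum}\label{quad}

A {\it quadruple} is a set of four different pairs $\pm c_1,\dots,\pm c_4$ in $C_1$ with $c_1+c_2+c_3+c_4\in2L$. It is {\it degenerate} if it consists of two sets of twins. A class of $L/2L$ is {\it empty} if it has no point in $K_1\times K_2$.

\begin{lemma}\label{key}
Suppose that $L$ is admissible, is not split, and has a non-degenerate quadruple $\pm c_1,\dots,\pm c_4$. Then
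\begin{enumerate}[label=(\roman*)]
\item the vectors $y(c_1),\dots,y(c_4)$ span $\R^2$, and
\item at least two classes of $L/2L$ are empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the signs and the numbering so that, with $c_{i+4}=-c_i$, the points $x(c_i)$ move monotonically around $\partial K_1$, making half a turn in four steps. Two consecutive points may coincide. By Lemma \ref{twin}(i), however, $x(c_i)$ and $x(c_{i+2})$ are always independent, and $x(c_{i+1})$ lies on the shorter arc between them. Define points of $L$ by
\[
P_i=\tfrac12(c_i-c_{i+1}+c_{i+2}-c_{i+3}).
\]
Then $P_{i+4}=-P_i$ and
\begin{equation}\label{id}
P_i+P_{i+1}=c_i,\qquad P_i-P_{i+2}=c_i-c_{i+1},\qquad P_i+P_{i+2}=c_{i+2}-c_{i+3}.
\end{equation}

\smallskip\noindent{\it Step 1: the size of the $P_i$.}
Let $w=c_i-c_{i+1}+c_{i+2}$. By Lemma \ref{alt} we have $F(w)\leq1$, with equality only if $x(c_{i+1})$ equals $x(c_i)$ or $x(c_{i+2})$. So $x(w)=\pm x(c_{i+3})$ would make the quadruple degenerate. From $2P_i=w-c_{i+3}$, strict convexity and (\ref{adm}) we get
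\begin{equation}\label{P}
0<F(P_i)<1\quad\text{and}\quad 1\leq G(P_i)<2 .
\end{equation}

Next we claim that
\begin{equation}\label{PP}
1<G(P_i\pm P_{i+2})<2 .
\end{equation}
The upper bound is clear from (\ref{id}). For the lower bound it suffices, by shifting indices, to consider $d=c_1-c_2$. Suppose that $G(d)\leq1$. Since $G(c_3),G(c_4)<1$, Lemma \ref{three} shows that a sum or difference of two of $d,c_3,c_4$ has $G<1$. Hence $G(\frac12(d\pm c_3\pm c_4))<1$ for at least two of the four choices of signs. But three of these choices give $P_1$, $-P_3$ and $P_4$. This contradicts (\ref{P}) and proves (\ref{PP}).

If $y(P_1)$ and $y(P_3)$ were parallel, then by (\ref{P}) one of $G(P_1\pm P_3)$ would be at least $2$. So they are independent, which proves (i).

\smallskip\noindent{\it Step 2: the points $P_1,\dots,P_4$ are independent modulo $2L$.}
By (\ref{P}) and (\ref{adm}), no $P_i$ lies in $2L$. By (\ref{id}), a sum of two or of all four of them is congruent to some $c_i$, or to $c_i+c_j$ with $1\leq i<j\leq4$. Such a sum is not in $2L$ by Lemma \ref{par}. A sum of three is congruent to one of the points
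\[
T=P_i+c_{i+1}=\tfrac12(c_i+c_{i+1}+c_{i+2}-c_{i+3}).
\]
Here $0<F(T)<2$ by (\ref{P}) and $G(T)<2$, so $T\notin2L$.

\smallskip\noindent{\it Step 3: if the class of $P_i$ is not empty then $G(P_i)=1$.}
Let $b\equiv P_i$ lie in $K_1\times K_2$. Both lattice points $\frac12(P_i\pm b)$ have $F<1$. By (\ref{P}) and (\ref{PP}) we may apply Lemma \ref{square} with $p=y(P_i)$ and $q=y(P_{i+2})$, and so one of them has $G<1$. Therefore $b=\pm P_i$, and $G(P_i)=1$.

\smallskip\noindent{\it Step 4: one of the classes of $P_1$, $P_3$ and $P_1+P_3$ is empty.}
Suppose not. Then $G(P_1)=G(P_3)=1$, and there is an $a\equiv P_1+P_3$ with $F(a)\leq 1$ and $G(a)\leq1$. Write
\[
y(a)=\a\,y(P_1)+\b\,y(P_3).
\]
Replacing each $c_i$ by $c_{i+2}$ turns $(P_1,P_3)$ into $(P_3,-P_1)$, and replacing each $c_i$ by $c_{3-i}$ exchanges $P_1$ and $P_3$. So we may assume that $\a\geq\b\geq0$.

Apply Lemma \ref{cone} with $p=y(P_1)$, $w=y(P_3)$ and $q=-y(P_2)$. Its hypotheses follow from (\ref{id}), (\ref{P}) and (\ref{PP}). It shows that $G<2$ at each of the points
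\begin{gather*}
a-P_1+P_3=a-c_1+c_2,\qquad a-P_1-P_3=a-c_3+c_4,\\ a+P_1+P_3+2P_2=a+c_1+c_2 .
\end{gather*}
All three lie in $2L$, so each of them either vanishes or has $F\geq2$. The first two do not vanish, by (\ref{PP}). Thus
\begin{equation}\label{big1}
F(a-c_1+c_2)\geq2\quad\text{and}\quad F(a-c_3+c_4)\geq2 .
\end{equation}

Suppose that $F(c_1+c_2)=F(c_2-c_5)\leq1$. The points $x(c_3)$ and $x(c_4)$ lie in this order on the shorter arc from $x(c_2)$ to $x(c_5)$. Two applications of Lemma \ref{arc}(ii) give $F(c_3-c_4)<1$, unless $x(c_3)=x(c_2)$ and $x(c_4)=x(c_5)$. The first alternative contradicts (\ref{big1}) and the second makes the quadruple degenerate. So $F(c_1+c_2)>1$. In particular the third point does not vanish either, and
\begin{equation}\label{big2}
F(a+c_1+c_2)\geq2 .
\end{equation}

By the triangle inequality, (\ref{big1}) and (\ref{big2}) give $F\geq1$ at $a\pm c_1$, at $a+c_2$ and at $c_1\pm c_2$. They also give $F(a-c_2)\geq1$, by Lemma \ref{alt} and the identity
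\[
a-c_3+c_4=(a-c_2)+(c_2-c_3+c_4).
\]
Lemma \ref{three} now says that $x(a)=0$ or $x(a)=\pm x(c_1)\pm x(c_2)$. If $x(a)=0$ then both $F(c_1-c_2)$ and $F(c_1+c_2)$ are at least $2$, which strict convexity forbids. The values $\pm x(c_1+c_2)$ are excluded because $F(c_1+c_2)>1$. If $x(a)=x(c_1-c_2)$ then $F(a-c_1+c_2)=0$, and if $x(a)=x(c_2-c_1)$ then $F(a-c_3+c_4)=2F(P_1)<2$. Both contradict (\ref{big1}). This completes Step 4.

\smallskip
After a shift of indices, Step 4 also shows that one of the classes of $P_2$, $P_4$ and $P_2+P_4$ is empty. The six classes in question are distinct by Step 2, so (ii) follows.
\end{proof}

\section{The critical lattices}

We treat rigid lattices according to the ranks $r_1$ and $r_2$, each of which is $2$, $3$ or $4$.

\begin{lemma}\label{low}
A rigid critical lattice $L$ with $r_1\leq3$ is split.
\end{lemma}

\begin{proof}
If $r_1=2$ then $L\cap(\R^2\times\{0\})$ is a lattice with three pairs of points on $\partial K_1$, and Lemmas \ref{hex} and \ref{cover} apply.

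Let $r_1=3$ and suppose that $L$ is not split. The span of $C_1$ is $\R^2\times\ell$ for a line $\ell$. Let $M=L\cap(\R^2\times\ell)$. By rigidity $C_1$ contains five different pairs, and these lie in different classes of $M/2M$. The subsets of these five that have even size and sum in $2M$ form a vector space over $\mathbb F_2$ of dimension at least $5-4$. No such subset has size two, so there is a quadruple. It is degenerate by Lemma \ref{key}(i). Let $v\in M$ be one of its gaps, so that $x(v)=0$ and $1\leq G(v)<2$.

Every point of $M$ can be moved by a multiple of $v$ to one with $G<1$. Hence the lattice $\G=x(M)$ is admissible for $K_1$. By Lemma \ref{twin}(i), our five pairs of contacts give at least three pairs of points of $\G$ on $\partial K_1$. Write $L=M+\Z g$. By Lemma \ref{hex} there are $p,p'\in g+M$ with
\[
F(p)<1,\qquad F(p')<1,\qquad F(p+p')<1.
\]
(If $x(g)\in\G$, take $p=p'$ with $x(p)=0$.)

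Use coordinates in the second plane in which $y(v)=(1,0)$ and $y(g)=(0,1)$. The line at height $1$ meets $\inte K_2$ in an open interval, possibly empty. So the set of $s$ for which $(s+\Z)\times\{1\}$ misses $\inte K_2$ has the form $J+\Z$ for a closed interval $J$. After adding multiples of $v$ we have, by (\ref{adm}), that $y(p)=(s,1)$ and $y(p')=(s',1)$ with $s,s'\in J$. Put $\theta=\frac12(s+s')$ and
\[
\Lambda=\Z(1,0)+\Z(\theta,1).
\]
No non-zero point of $\Lambda$ at height $0$, $1$ or $2$ lies in $\inte K_2$. At height $0$ this holds because $G(v)\geq1$, at height $1$ because $\theta\in J$, and at height $2$ by (\ref{adm}) applied to $p+p'+\Z v$.

Suppose that $z=j(1,0)+k(\theta,1)\in K_2$ with $j,k\in\Z$ and $k\geq3$. Apart from $z$, the triangle with vertices $z$ and $(\pm\frac12,0)$ lies in $\inte K_2$. Its section at height $1$ has center $\theta+\frac jk$ and radius $\frac12-\frac1{2k}$. This section contains a point of $\Lambda$ unless $\frac jk\in\frac12+\Z$, and in that case $\frac2kz$ is a point of $\Lambda$ in the triangle at height $2$. So there is no such $z$, and $\Lambda$ is admissible for $K_2$.

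Now $\det L=\det\G\det\Lambda$. Since $L$ is critical, (\ref{triv}) shows that $\Lambda$ is critical. By Lemma \ref{hex}(i), two of its three pairs of boundary points have odd height, and by the last paragraph that height is $\pm1$. So the line at height $1$ meets $\inte K_2$ in the interval between two consecutive points of $\Lambda$, and $J+\Z=\theta+\Z$. Thus every point of $g+M$ with $F<1$ can be moved by a multiple of $v$ to one with $y=(\theta,1)$.

If $x(g)\in\G$, it follows that $L\supset\{0\}\times\Lambda$. Otherwise we apply this to points above the $z_1,z_2,z_3$ of Lemma \ref{hex} and take differences, to get $L\supset\G\times\{0\}$. In both cases $L$ is split by Lemmas \ref{hex} and \ref{cover}, a contradiction.
\end{proof}

\begin{lemma}\label{high}
A rigid critical lattice $L$ with $r_1=r_2=4$ is split.
\end{lemma}

\begin{proof}
Suppose that $L$ is not split. Each of $C_1$ and $C_2$ contains at least seven pairs. By Lemma \ref{par}, at most one class of $L/2L$ is empty. So by Lemma \ref{key}(ii) every quadruple is degenerate.

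Choose seven contacts $c\in C_1$ for which the forms $f_c$ are linearly independent. Their subsets of even size with sum in $2L$ form a vector space over $\mathbb F_2$ of dimension at least $7-5$. No such subset has size two, and hence at most one has size six. So there are two different quadruples among the seven, and these must overlap.

By Lemma \ref{twin}(i) a pair has at most one twin. Therefore the two quadruples together consist of three disjoint sets of twins, one of which belongs to both. The three gaps are congruent modulo $2L$, so by Lemma \ref{twin}(ii) they are all equal to $\pm v$ for one $v$. For twins $c,c'$ with $x(c)=x(c')$ and this gap we have
\[
f_c(D)-f_{c'}(D)=\pm n_{x(c)}(Dv).
\]
Three linear forms in $Dv\in\R^2$ are linearly dependent. This contradicts the choice of the seven contacts.
\end{proof}

\subsection*{Proof of Theorem \ref{t2}}
By Lemmas \ref{low} and \ref{high}, and the symmetry between the factors, every rigid critical lattice is split. Such lattices exist by Lemma \ref{rigid}. Hence equality holds in (\ref{triv}), and a split lattice is critical exactly when $\G$ and $\Lambda$ are.

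By Lemma \ref{rigid} it remains to see that the split critical lattices form a closed set. By Lemma \ref{hex}, and up to an exchange of the factors, each has a basis
\[
(u,0),\quad(w,0),\quad(z,u'),\quad(z',w'),
\]
where $u,w\in\partial K_1$ and $u',w'\in\partial K_2$ are bases of critical lattices and $z,z'\in K_1$. The set of such bases is compact, and each of them generates a split critical lattice.\qed

\subsection*{Proof of Theorem \ref{t1}}
The strictly convex case has just been proved. In general, adding a small multiple of the Euclidean norm to $F$ and to $G$ gives strictly convex domains $K_i'$ with $K_i'\subset K_i\subset(1+\varepsilon)K_i'$. Then
\[
\D(K_1\times K_2)\geq\D(K_1')\D(K_2')\geq(1+\varepsilon)^{-4}\D(K_1)\D(K_2).
\]
Let $\varepsilon\rightarrow0$ and use (\ref{triv}).\qed

\section{Two linear forms in two variables}

\subsection*{Proof of Theorem \ref{t3}}
For $t\geq 1$ consider the lattice of determinant one
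\[
L_t=\{(t^{-1}q,\ t(p-\Theta q));\ p,q\in\Z^2\}.
\]
By Theorem \ref{t1} we have $\D(K_1\times\kappa K_2)=1$. So $L_t$ has a non-zero point in this closed body, since otherwise a slightly contracted copy of $L_t$ would be admissible. For large $t$ this point has $q\neq0$, which gives (\ref{dir}).

If $0<\kappa'<\kappa$ then $\D(K_1\times\kappa'K_2)<1$. Dilating a critical lattice, we see that the lattices of determinant one with no non-zero point in $K_1\times\kappa'K_2$ form a non-empty open set. For almost every $\Theta$ the trajectory $L_t$, parametrized by $\log t$, is equidistributed in the space of lattices of determinant one (see \cite{KSW}). It therefore meets each of these open sets for arbitrarily large $t$.\qed

\section{Concluding remarks}

Strict convexity cannot be dropped from Theorem \ref{t2}. When both factors are squares, any lattice with a unipotent triangular basis is critical. If the coordinates are taken alternately from the two factors and the entries are generic, it is not split.

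The argument uses the group $L/2L$ throughout, so it does not apply to packings by arbitrary translates. We do not know whether such a packing of the product of two plane domains can be denser than the best lattice packing. Nor do we know whether Theorem \ref{t1} extends to a product of three plane domains. There the deformation argument yields at best $33$ pairs of contacts, against $63$ non-zero classes.

\appendix
\section{Lemmas about plane norms}

Throughout this appendix $\|\cdot\|$ is a strictly convex norm on $\R^2$. Thus the triangle inequality is strict for independent vectors. The first three lemmas are of a familiar kind in the geometry of normed planes (compare \cite{MSW}), and we prove them in the forms we use.

\begin{lemma}\label{three}
Let $p_1,p_2,p_3$ have norm at most $1$, and suppose that $\|p_i\pm p_j\|\geq1$ for all $i\neq j$ and both signs. Then either one of them is $0$ and the other two are unit vectors, or all three are unit vectors and $p_1\pm p_2\pm p_3=0$ for some choice of signs.
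\end{lemma}

\begin{proof}
We may assume that none is $0$. After changing signs and order there is a relation $p_1+\l p_2+\mu p_3=0$ with $1\geq\l\geq\mu\geq0$ and $\l>0$. The vector $p_1+p_2=(1-\l)p_2-\mu p_3$ has norm at least $1$, so $\l=\mu$. If $\l<1$, strict convexity forces $p_2=-p_3$, which is excluded. Hence $p_1+p_2+p_3=0$, and each $p_i$ has the same norm as the sum of the other two.
\end{proof}

\begin{lemma}\label{alt}
Let $p,w$ be independent unit vectors and let $u$ be a unit vector on the shorter arc between them. Then $\|p-u+w\|\leq1$, with equality only if $u=p$ or $u=w$.
\end{lemma}

\begin{proof}
We may assume that $u=\a p+\b w$ with $\a\geq\b>0$. Then $\a+\b>1$ and $\a<1+\b$. If $\b\leq1$ the norm is at most $|1-\a|+1-\b<1$. If $\b>1$ then
\[
\b(u-p-w)=(\b-1)u+(\a-\b)p,
\]
so the norm is at most $(\a-1)/\b<1$.
\end{proof}

\begin{lemma}\label{arc}
Let $\|q\|\geq1$.
\begin{enumerate}[label=(\roman*)]
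\item The unit vectors $u$ with $\|u-q\|<1$ form an open arc, possibly empty, which lies strictly on one side of a line through $0$.
\item If $q$ and $w$ are unit vectors with $\|w-q\|\leq1$, then $\|u-q\|<1$ for every unit vector $u\neq w$ on the shorter arc from $q$ to $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The length of a chord of the unit ball parallel to $q$ is a strictly concave function of its position. So at most two unit vectors satisfy $\|u-q\|=1$. Since $u=-q/\|q\|$ has $\|u-q\|>1$, the set in (i) is either empty or is one of the arcs bounded by two such vectors. A linear form of norm one that takes the value $\|q\|$ at $q$ is positive on this arc. In (ii) the arc contains $q$ and its closure contains $w$.
\end{proof}

\begin{lemma}\label{square}
Suppose that $\|p\|,\|q\|\geq1$ and that $\|p+q\|,\|p-q\|<2$. If $\|b\|\leq1$ then $\|p+b\|<2$ or $\|p-b\|<2$.
\end{lemma}

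\begin{proof}
The vectors $p,q$ are independent. Changing the signs of $b$ and $q$ if necessary, write $b=\a p+\b q$ with $\a,\b\geq0$. From $(\a+\b)q=b+\a(q-p)$ we get $\b\leq1+\a$. So $p'=p-\frac{\b}{1+\a}q$ lies between $p+q$ and $p-q$, and $\|p'\|<2$. The identity
\[
(2\a+1)(p-b)=(1+\a)p'-2\a b
\]
now gives $\|p-b\|<2$.
\end{proof}

\begin{lemma}\label{cone}
Let $p,w$ be unit vectors with $\|p+w\|,\|p-w\|>1$, and let $q$ satisfy
\begin{equation}\label{qq}
\|q\|\geq1,\qquad\|q-p\|<1,\qquad\|q-w\|<1 .
\end{equation}
If $a=\a p+\b w$ with $\a\geq\b\geq0$ and $\|a\|\leq1$, then
\[
\|a-p+w\|<2,\qquad\|a-p-w\|<2,\qquad\|a+p+w-2q\|<2 .
\]
\end{lemma}

\begin{proof}
We have $\b<1$. This is clear if $\a=0$, and otherwise it follows from $\a(p+w)=a+(\a-\b)w$. If $\a<1$ then $\|a-p\pm w\|<(1-\a)+(1+\b)\leq2$ by strict convexity. If $\a\geq1$ then $\a(a-p)=(\a-1)a+\b w$ gives $\|a-p\|<1$. This proves the first two inequalities.

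Next we show that every $q$ satisfying (\ref{qq}) lies in the cone spanned by $p$ and $w$. Let $\hat q=q/\|q\|$. Then $\hat q-p$ is a convex combination of $q-p$ and $-p$ with positive weight on the first, so $\|\hat q-p\|<1$. Likewise $\|\hat q-w\|<1$. By Lemma \ref{arc}(i) the vectors $p,w,\hat q$ lie strictly on one side of a line through $0$. Since $\|p-w\|>1$, Lemma \ref{arc}(ii) shows that neither $p$ nor $w$ can be the middle one of the three. So $q=\a'p+\b'w$ with $\a',\b'\geq0$, and $\a'+\b'\geq\|q\|$.

It follows that $\|p+w-q\|\leq1$. Otherwise $p+w-q$ would also satisfy (\ref{qq}), and the coefficients of $q$ and of $p+w-q$ would add up to more than $2$.

Finally, write $a=tu$ with $0\leq t\leq1$ and $u$ a unit vector on the shorter arc from $p$ to $w$. By Lemma \ref{arc}(i) we have $\|u-q\|<1$. Therefore
\[
a+p+w-2q=t\big((u-q)+(p+w-q)\big)+(1-t)\big((p-q)+(w-q)\big)
\]
has norm less than $2$.
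\end{proof}

\end{document}
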